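\documentclass[english]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}

\title{A logarithmic spectral gap theorem in compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
On a compact semisimple Lie group, every symmetric probability measure whose support generates a dense subgroup has a gap at least $c/\log\|\lambda\|$ in the representation of large highest weight $\lambda$, with no algebraicity assumption. On a compact simple Lie group, almost every pair of elements produces a $\delta$-net with words of the optimal length $O(\log\frac1\delta)$.
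\end{abstract}

\section{Introduction}

Let $G$ be a connected compact semisimple Lie group. We estimate the spectral gap of a probability measure on $G$ when nothing is known about the arithmetic of its support. Write $(\pi_\lambda,V_\lambda)$ for the irreducible representation with highest weight $\lambda$ and, for a Borel probability measure $\mu$, put
$$\hat\mu(\lambda)=\int_G\pi_\lambda(g)\,d\mu(g),\qquad \gap_R(\mu)=1-\max_{0<\|\lambda\|\leq R}\|\hat\mu(\lambda)\|_{op}.$$
The measure is \emph{adapted} when its support generates a dense subgroup. A symmetric measure has a \emph{spectral gap} when $\gap_R(\mu)$ is bounded below independently of $R$.

After the work of Bourgain and Gamburd on unitary groups \cite{BG1,BG2}, Benoist and de Saxc\'e \cite{BdS} proved that an adapted measure on a simple group has a spectral gap provided the matrices $\Ad g$, for $g$ in its support, have algebraic entries in a fixed basis. He and de Saxc\'e \cite{HdS} extended this to semisimple groups. The assumption on the entries is conjectured to be superfluous. Our first theorem removes it at the price of one logarithm.

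\begin{theorem}\label{gapthm}
Let $G$ be a connected compact semisimple Lie group. There are constants $c,R_0>0$ such that for every Borel probability measure $\mu$ on $G$ and all $R\geq R_1\geq R_0$,
$$\gap_R(\mu)\geq c\,\frac{\log R_1}{\log R}\,\gap_{R_1}(\mu).$$
In particular, if $\mu$ is symmetric and adapted, there is $c_\mu>0$ such that
$$\|\hat\mu(\lambda)\|_{op}\leq 1-\frac{c_\mu}{\log(2+\|\lambda\|)}\qquad\text{for all }\lambda\neq0.$$
\end{theorem}

The best earlier estimate we know for general measures is due to Varj\'u \cite[Theorem~6]{Var}. It reads $\gap_R(\mu)\geq c\gap_{R_0}(\mu)(\log R)^{-A}$, where the exponent $A=A(G)$ lies in $(1,2]$ and equals $2$ for $SU(2)$. Theorem~\ref{gapthm} lowers the exponent to $1$ for every group. It gives the following rate of equidistribution, in which Varj\'u's bound would give $n^{1/(A+1)}$ instead of $\sqrt n$ (compare \cite{Bor}).

\begin{corollary}\label{rate}
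If $\mu$ is symmetric and adapted, there are $c,C>0$ such that $|\int f\,d\mu^{*n}-\int f\,dx|\leq Ce^{-c\sqrt n}$ for every $n$ and every $1$-Lipschitz function $f$ on $G$.
\end{corollary}

One of the main consequences of a spectral gap is that words of length $O(\log\frac1\delta)$ in the generators are $\delta$-dense \cite{HRC}. A volume count shows that no smaller order of magnitude is possible. For generic generators we obtain this consequence with no loss at all.

\begin{theorem}\label{netthm}
Let $G$ be a connected compact simple Lie group. There is a constant $C$, depending only on $G$, such that for almost every pair $(a,b)\in G\times G$ and all small enough $\delta>0$, every element of $G$ lies within distance $\delta$ of a word of length at most $C\log\frac1\delta$ in $a^{\pm1},b^{\pm1}$.
\end{theorem}

The corresponding statement for all topological generating sets was raised by Harrow, Recht and Chuang \cite{HRC}. To our knowledge, a logarithmic bound was previously available only through the algebraic case, which has measure zero. For arbitrary generators, Kuperberg \cite{Kup} improved the Solovay--Kitaev theorem to length $(\log\frac1\delta)^{1.45}$, and Yehuda \cite{Yeh} recently lowered the exponent further in $SU(2)$.

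We do not prove the spectral gap conjecture. Nor do we prove its almost everywhere version, due to Gamburd, Jakobson and Sarnak \cite{GJS} (see \cite{PS} for a recent zero-one law). Remarks~\ref{limitone} and~\ref{limittwo} indicate where our arguments stop.

\paragraph{}
Theorem~\ref{gapthm} and its corollary are proved in Section~\ref{scale}, and Theorem~\ref{netthm} in Section~\ref{generic}. The two sections are independent.

\paragraph{}
We fix an $\Ad$-invariant inner product on the Lie algebra $\fg$, and the associated bi-invariant distance on $G$. Our notation is as follows.
\begin{itemize}
\item[-] Both $x=O(y)$ and $x\ll y$ mean $|x|\leq Cy$. Unless stated otherwise, $C$ depends only on $G$.
\item[-] $\#A$ is the cardinality of a set $A$, and $|A|$ is its measure. $N(A,\delta)$ is the least number of balls of radius $\delta$ needed to cover $A$.
\end{itemize}

\section{The spectral gap at a given scale}\label{scale}

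Fix a maximal torus, with Lie algebra $\ft$, and a system of positive roots, with half-sum $\rho$. We view weights as real linear forms on $\fg$ that vanish on $\ft^\perp$, so that $X\in\ft$ multiplies a vector of weight $\nu$ by $i\nu(X)$. Let $(X_k)$ be an orthonormal basis of $\fg$ adapted to $\ft\oplus\ft^\perp$. The eigenvalue of the Casimir operator (see \cite{Kna}) gives, for $v\in V_\lambda$,
\begin{equation}\label{casimir}
\sum_k\|d\pi_\lambda(X_k)v\|^2=c_\lambda\|v\|^2,\qquad c_\lambda=\|\lambda\|^2+2\langle\lambda,\rho\rangle\geq\|\lambda\|^2.
\end{equation}

\begin{definition}
Given a probability measure $\mu$ and a unitary representation $\pi$ of $G$, the \emph{energy} of a vector $v$ is
$$\cE(v)=\frac12\iint\|\pi(g)v-\pi(h)v\|^2\,d\mu(g)\,d\mu(h)=\|v\|^2-\|\pi(\mu)v\|^2.$$
The least energy of a unit vector in $V_\lambda$ is $\gamma(\lambda)=1-\|\hat\mu(\lambda)\|_{op}^2$. We write $\gamma_R$ for the minimum of $\gamma(\lambda)$ over $0<\|\lambda\|\leq R$.
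\end{definition}

Since $\gap_R(\mu)\leq\gamma_R\leq2\gap_R(\mu)$, we may work with $\gamma_R$. The main step passes from frequency $\|\lambda\|$ to frequency about $\|\lambda\|^{1/2}$, while little more than doubling the energy.

\begin{proposition}[Descent]\label{descent}
There are $c,C>0$, depending only on $G$, such that for every $\mu$, every dominant weight $\lambda$, every integer $1\leq N\leq c\|\lambda\|$ and every $R\geq C$,
$$\gamma(\lambda)\geq\frac12\Big(1-\frac1{\sqrt N}-\frac{CN\|\lambda\|}{R^2}\Big)\gamma_R.$$
\end{proposition}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem~\ref{gapthm}]
Let $t$ be large and $t'=\frac t2+2\log t$. If $0<\|\lambda\|\leq e^{t'}$, then $\gamma(\lambda)\geq\gamma_{e^{t'}}$. If $e^{t'}<\|\lambda\|\leq e^t$, Proposition~\ref{descent} with $N=\lceil t^2\rceil$ and $R=e^{t'}$ gives $\gamma(\lambda)\geq\frac12(1-O(1/t))\gamma_{e^{t'}}$. Hence
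$$t\,\gamma_{e^t}\geq\Big(1-O\Big(\frac{\log t}t\Big)\Big)\,t'\,\gamma_{e^{t'}}.$$
Start from $t=\log R$ and iterate until the first value that is at most $\log R_1$. This value is at least $\frac12\log R_1$. The successive values decrease geometrically, so the product of the factors $1-O(\frac{\log t}t)$ is at least $\frac12$ when $R_0$ is large. We get $\gamma_R\log R\geq\frac14\gamma_{R_1}\log R_1$, which is the first assertion.

Let now $\mu$ be symmetric and adapted. If $\|\hat\mu(\lambda)\|_{op}=1$, some nonzero $v$ satisfies $\pi_\lambda(g)v=\pm v$ on the support of $\mu$. The line $\C v$ is then $G$-invariant, so $\lambda=0$. Thus $\gap_{R_0}(\mu)>0$, and the second assertion follows.
\end{proof}

To prove Proposition~\ref{descent}, we turn a vector of small energy into a function on $G$ whose fastest oscillation is carried by a scalar phase, and then remove that phase by taking a Hermitian square. Tensor squares were used to lower frequencies by Lindenstrauss and Varj\'u \cite{LV}, in the group of Euclidean isometries. Here the square must be normalized so that its cost is exactly $2$. The following is the rank one case of an inequality of Araki and Yamagami \cite{AY}.

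\begin{lemma}\label{square}
For $u\in\C^N$, let $q(u)=u\otimes\bar u/\|u\|$, with $q(0)=0$. Then $\|q(u)\|=\|u\|$, $q(e^{i\theta}u)=q(u)$, and
$$\|q(u)-q(u')\|^2\leq2\|u-u'\|^2.$$
\end{lemma}
\begin{proof}
Only the inequality needs proof. Write $a=\|u\|$, $b=\|u'\|$ and $|\langle u,u'\rangle|=abs$. The left-hand side equals $a^2+b^2-2abs^2$, and the right-hand side is at least $2(a^2+b^2-2abs)$. The difference between these two quantities is $(a-b)^2+2ab(1-s)^2\geq0$.
\end{proof}

The phase comes from vectors whose weight is close to the highest one.

\begin{lemma}\label{string}
There is $c>0$ such that whenever $1\leq N\leq c\|\lambda\|$, the space $V_\lambda$ contains orthonormal vectors $e_0,\dots,e_{N-1}$ with
$$\sum_k\|d\pi_\lambda(X_k)e_j-i\lambda(X_k)e_j\|^2\ll N\|\lambda\|\qquad(0\leq j<N).$$
\end{lemma}
\begin{proof}
As $G$ is semisimple, some simple root $\alpha$ has $\langle\lambda,\alpha^\vee\rangle\geq c\|\lambda\|$. So $\lambda-j\alpha$ is a weight of $V_\lambda$ for $0\leq j<N$. Let $e_j$ be a unit vector of that weight. The $X_k$ in $\ft$ contribute $j^2\|\alpha\|^2$ to the sum. By \eqref{casimir}, those in $\ft^\perp$ contribute
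$$c_\lambda-\|\lambda-j\alpha\|^2\leq2\langle\lambda,\rho\rangle+2j\langle\lambda,\alpha\rangle.$$
Both contributions are $O(N\|\lambda\|)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{descent}]
Let $v\in V_\lambda$ be a unit vector of energy $\gamma(\lambda)$, and write $\pi=\pi_\lambda$. Define
$$u(x)=\Big(\frac{\dim V_\lambda}N\Big)^{1/2}\big(\langle v,\pi(x)e_j\rangle\big)_{0\leq j<N}\in\C^N,\qquad\Phi(x)=q(u(x)).$$
We let $G$ act on vector-valued functions by left translation. By Schur orthogonality, the map $v\mapsto u$ is an equivariant isometry into $L^2(G,\C^N)$, and $\int u_j\bar u_l=\delta_{jl}/N$. Lemma~\ref{square} then gives
\begin{equation}\label{energy}
\|\Phi\|_2=1,\qquad\cE(\Phi)\leq2\gamma(\lambda).
\end{equation}
Write $\Phi=\sum_\nu\Phi_\nu$ for the decomposition into isotypic components.

The constant component is small. Using $|\langle u(x),u(y)\rangle|\leq\|u(x)\|\|u(y)\|$ and then the Cauchy--Schwarz inequality,
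\begin{equation}\label{low}
\|\Phi_0\|^2=\iint\frac{|\langle u(x),u(y)\rangle|^2}{\|u(x)\|\|u(y)\|}\,dx\,dy
\leq\Big(\iint|\langle u(x),u(y)\rangle|^2\,dx\,dy\Big)^{1/2}=\frac1{\sqrt N}.
\end{equation}

The high frequencies are small too. For $X\in\fg$ and $s\in\R$, Lemma~\ref{square} and Schur orthogonality give
\begin{align*}
\int\|\Phi(x\exp sX)-\Phi(x)\|^2dx&\leq2\int\|u(x\exp sX)-e^{-is\lambda(X)}u(x)\|^2dx\\
&=\frac2N\sum_j\|\pi(\exp sX)e_j-e^{is\lambda(X)}e_j\|^2\\
&\leq\frac{2s^2}N\sum_j\|d\pi(X)e_j-i\lambda(X)e_j\|^2.
\end{align*}
Right translations commute with the isotypic projections, so any finite sum of the $\Phi_\nu$ satisfies the same bound. Divide by $s^2$, let $s$ tend to $0$, and sum over $X=X_k$. By \eqref{casimir} and Lemma~\ref{string}, $\sum_\nu c_\nu\|\Phi_\nu\|_2^2\ll N\|\lambda\|$. Therefore
\begin{equation}\label{high}
\sum_{\|\nu\|>R}\|\Phi_\nu\|_2^2\ll\frac{N\|\lambda\|}{R^2}.
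\end{equation}
Finally, $\cE(\Phi)=\sum_\nu\cE(\Phi_\nu)\geq\gamma_R\sum_{0<\|\nu\|\leq R}\|\Phi_\nu\|_2^2$. The proposition follows from \eqref{energy}, \eqref{low} and \eqref{high}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rate}]
We may assume that $f$ has mean zero. The function $F(x)=\int f(xg)\,d\mu^{*n}(g)$ is $1$-Lipschitz with mean zero, so $|F(1)|^{\dim G+2}\ll\|F\|_2^2$. By \eqref{casimir}, the part of $f$ with frequencies above $R$ has $L^2$-norm $O(1/R)$. Theorem~\ref{gapthm} thus gives $\|F\|_2\ll e^{-c_\mu n/\log(2+R)}+1/R$. Take $R=e^{\sqrt n}$.
\end{proof}

\begin{remark}\label{limitone}
The logarithm in Theorem~\ref{gapthm} comes entirely from the factor $2$ of Lemma~\ref{square}, which is paid about $\log_2\log R$ times. That factor cannot be lowered for the map $q$.
\end{remark}

\section{Generic pairs}\label{generic}

From now on $G$ is simple, of dimension $d$. For a pair $(a,b)$, we write $B(n)$ for the set of products of at most $n$ elements of $\{a^{\pm1},b^{\pm1}\}$.

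In \cite{BdS}, algebraicity serves to keep distinct words exponentially far apart. For almost every pair in $SO(3)$, Kaloshin and Rodnianski \cite{KR} proved that distinct words of length $n$ are $e^{-O(n^2)}$-separated, but exponential separation is not known. We show that it holds for an exponentially large family of words, and that this is enough.

\subsection{From exponential growth to dense words}

Our goal is the following statement.

\begin{proposition}\label{growth}
There are $c>0$ and $C\geq1$, depending only on $G$, such that almost every pair $(a,b)$ generates a dense subgroup and satisfies
$$N(B(n),e^{-Cn})\geq e^{cn}\qquad\text{for all large }n.$$
\end{proposition}

To derive Theorem~\ref{netthm}, we use the product theorem of de Saxc\'e \cite[Theorem~3.9]{dS}, in the form quoted in \cite{BdS}.

\begin{theorem}\label{product}
The identity has a neighborhood $U$ in $G$ with the following property. For all $\alpha\in(0,d)$ and $\kappa>0$, there are $\epsilon_0,\tau>0$ such that, when $\delta$ is small enough, any set $A\subset U$ with
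\begin{enumerate}
\item $N(A,\delta)\leq\delta^{-d+\alpha-\epsilon_0}$,
\item $N(A,r)\geq r^{-\kappa}\delta^{\epsilon_0}$ for every $r\geq\delta$,
\item $N(AAA,\delta)\leq\delta^{-\epsilon_0}N(A,\delta)$,
\end{enumerate}
lies within distance $\delta^\tau$ of a proper closed connected subgroup.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{netthm}]
Fix a pair as in Proposition~\ref{growth}, and take $\alpha=\frac15$ and $\kappa=c/C$. For $\delta$ small, put $n_j=6^j\lceil\log\frac1\delta\rceil$ and $A_j=B(2n_j)\cap U$.

Covering $G$ by $O(1)$ small balls and translating, we see that $N(A_j,r)\gg N(B(n_j),r)$ for all $r$. Proposition~\ref{growth}, used with $n=\lfloor\frac1C\log\frac1r\rfloor$, then shows that $A_j$ satisfies the second condition of Theorem~\ref{product} once $\delta$ is small.

The conclusion of that theorem fails for $A_j$. Indeed, $\Ad G$ is irreducible and the Grassmannians of $\fg$ are compact. So there are a finite subset of $\langle a,b\rangle\cap U$ and $\eta>0$ such that every nonzero proper subspace of $\fg$ is moved by at least $\eta$ by some element of this subset. For small $\delta$ the subset is contained in $A_j$, and it cannot be $\delta^\tau$-close to a proper closed connected subgroup.

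Consequently, as long as $N(A_j,\delta)\leq\delta^{-d+\alpha}$, we have
$$N(B(n_{j+1}),\delta)\geq N(A_jA_jA_j,\delta)\gg\delta^{-\epsilon_0}N(B(n_j),\delta).$$
Hence there is $m\ll\log\frac1\delta$ such that $N(B(m),\delta)\geq\delta^{-d+\alpha}$.

We conclude with the usual multiplicity argument (compare \cite{Gow,BdS}). Let $f$ be the indicator function of the $\delta$-neighborhood of $B(m)$, normalized to have integral $1$. It is symmetric and $\|f\|_2^2\ll\delta^{-\alpha}$. Parseval's formula gives $\|\hat f(\lambda)\|_{op}^2\leq\|f\|_2^2/\dim V_\lambda$. Moreover $\|\pi_\lambda(g)-1\|_{op}\leq\|\lambda\|\,d(g,1)$ and $\|\lambda\|\ll\dim V_\lambda$. By Fourier inversion,
$$|f^{*4}(g)-f^{*4}(1)|\leq\sum_\lambda\dim V_\lambda\,\tr(\hat f(\lambda)^4)\,\|\pi_\lambda(g)-1\|_{op}\ll\|f\|_2^4\,d(g,1).$$
Since $f^{*4}(1)=\|f*f\|_2^2\geq1$, the function $f^{*4}$ is positive on the ball of radius $\delta^{1/2}$ about the identity. Every point of this ball is therefore within $4\delta$ of $B(4m)$.

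Apply this successively at the scales $\delta_k=\delta_0^{(3/2)^k}$, with $\delta_0$ small enough that $4\delta_k\leq\delta_{k+1}^{1/2}$. The first approximation, to within $\delta_0^{1/2}$, is provided by density. The lengths of the successive corrections form a geometric series, and the theorem follows.
\end{proof}

\subsection{Separating words}

Proposition~\ref{growth} rests on a statement about polynomials. For a map $f:\R\to\R^D$, let $\|f\|_\infty$ be the maximum on $[-1,1]$ of the absolute values of its coordinates.

\begin{proposition}\label{projection}
There is an absolute constant $C_0$ such that the following holds for all large $n$. Let $1\leq L\leq n$, and let $\cF$ be a set of at most $e^n$ polynomial maps $\R\to\R^D$ of degree at most $L$. Assume that $\|f\|_\infty\leq e^n$ for all $f\in\cF$, and that $\|f-g\|_\infty\geq e^{-n}$ for distinct $f,g\in\cF$. Put
$$Q=C_0(n+Ln^{3/5}).$$
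Then, for all $x\in[-1,1]$ outside a set of measure at most $n^{-2}$, the set $\{f(x)\,|\,f\in\cF\}$ contains at least $\frac14(\#\cF)^{1/D}$ points that are $e^{-Q}$-separated.
\end{proposition}

This is a restricted projection theorem for the moment curve. For fixed degree, sharp results of this kind are due to Gan, Guo and Wang \cite{GGW}; see also Zahl \cite{Zahl}. The point here is that the degree may be as large as $n^{2/5}$ while $Q$ remains linear in $n$.

Words of length $n$ have degree about $n$ in the generators, so we apply the proposition twice. The first application gives blocks that are separated at a superexponential scale.

\begin{lemma}\label{blocks}
There is $c>0$, depending only on $G$, such that almost every pair $(a,b)$ has the following properties, where $b'=aba^{-1}$.
\begin{itemize}
\item The closure of $\langle b\rangle$ is a maximal torus, and $\langle b,b'\rangle$ is dense in $G$.
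\item For all large $\ell$, there are at least $e^{c\ell}$ positive words $X$ of length $\ell$ in $b,b'$ such that the matrices $\Ad(Xb'X^{-1})$ are $e^{-O(\ell^{8/5})}$-separated. The implied constant may depend on $(a,b)$.
\end{itemize}
\end{lemma}
\begin{proof}
Almost every $b$ generates a dense subgroup of a maximal torus $T$, with Lie algebra $\ft$. For almost every $a$, the space $\Ad(a)\ft$ has a nonzero projection to each real root plane, by analyticity and irreducibility of $\Ad$. The Lie algebra of the closure of $\langle b,b'\rangle$ is $T$-invariant and contains $\ft$ and $\Ad(a)\ft$, so it equals $\fg$.

For the second property, fix a basis of $\fg$ with rational structure constants. The elements $g$ such that $\Ad g$ has algebraic entries form a dense subgroup. By Tits' theorem \cite{Tits}, it contains $a_0,b_0$ whose adjoint matrices freely generate a free group. By Liouville's inequality, the adjoint matrices of distinct reduced words of length at most $m$ in $a_0,b_0$ are $e^{-O(m)}$-separated.

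The group $G\times G$ is a product of finitely many circle subgroups. Parametrize each circle by $(1+i\theta)/(1-i\theta)$, and repeat each factor twice to account for the missing point. This gives a surjective analytic map $\Psi:\R^k\to G\times G$. For $(a,b)=\Psi(\theta)$, the entries of $\Ad a^{\pm1}$ and $\Ad b^{\pm1}$ are rational functions of $\theta$ with a common polynomial denominator $p\geq1$. Choose $\theta_0$ with $\Psi(\theta_0)=(a_0,b_0)$.

Fix $\xi\in\R^k$ and let $(a,b)=\Psi(\theta_0+x\xi)$. As $X$ runs over the $2^{\ell-1}$ positive words of length $\ell$ in $b,b'$ that end in $b$, the elements $Xb'X^{-1}$ are distinct in the free group on $a,b$, and have length at most $6\ell+3$. The maps
$$x\mapsto p(\theta_0+x\xi)^{6\ell+3}\Ad(Xb'X^{-1})$$
are polynomial, of degree $O(\ell)$ and norm $e^{O(\ell)}$, with constants depending on $\xi$. Their values at $x=0$ are $e^{-O(\ell)}$-separated. So Proposition~\ref{projection} applies with $D=d^2$ and $L=n$, where $n$ is a large multiple of $\ell$. By the Borel--Cantelli lemma, the second property holds for almost every $x\in[-1,1]$, with any $c<d^{-2}\log2$.

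By Fubini's theorem, it holds for almost every $\theta\in\R^k$. By Sard's theorem, a set of positive Haar measure has a preimage of positive measure under $\Psi$. Hence the property holds for almost every pair.
\end{proof}

In the second application we multiply $a$ on the right by an element of the torus containing $b$. This deformation, which is Goldman's twist flow \cite{Gol}, changes neither $b$ nor $b'$. A long word made of few blocks therefore has small degree in the twist parameter.

\begin{proof}[Proof of Proposition~\ref{growth}]
Let $(a,b)$ be as in Lemma~\ref{blocks}, and let $T$ be the closure of $\langle b\rangle$. Choose positive roots for $T$, an irreducible representation $V$ with regular highest weight, a unit highest weight vector $v$, and a regular dominant cocharacter $z\mapsto\omega(z)\in T$. Up to conjugation, these choices can be made once and for all. On $V$, the matrix $\omega(z)$ is a Laurent polynomial with exponents in some fixed range $[-M,M]$, and its leading coefficient is the orthogonal projection to $\C v$.

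Let $n$ be large, $\ell=\lfloor n^{3/5}\rfloor$ and $k=\lfloor n^{2/5}\rfloor$. The map $gT\mapsto\C gv$ embeds $G/T$ in the projective space of $V$, and $gT\mapsto\Ad(gbg^{-1})$ is smooth. So the lines $\C Xav$, for $X$ as in Lemma~\ref{blocks}, are $e^{-O(\ell^{8/5})}$-separated.

Since $\langle b,b'\rangle$ is dense, there is a word $Y_0$ in $b^{\pm1},b'^{\pm1}$, of length bounded independently of $n$, such that $Y_0Xa$ is close to the identity for a fixed positive proportion of these $X$. The corresponding words $Y=Y_0X$ form a set $\mathcal Y$ with $e^{c\ell/2}\leq\#\mathcal Y\leq2^\ell$, and for distinct $Y,Y'\in\mathcal Y$,
$$|\langle Yav,v\rangle|\geq\tfrac12,\qquad\dist(Yav,\C Y'av)\geq e^{-O(\ell^{8/5})}.$$

For $(Y_1,\dots,Y_k)\in\mathcal Y^k$ and $|z|=1$, let
$$W(z)=Y_1a\omega(z)\,Y_2a\omega(z)\cdots Y_ka\omega(z).$$
As $b'=(a\omega(z))b(a\omega(z))^{-1}$, this is a word of length at most $4n$ in the pair $(a\omega(z),b)$.

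Let $W,W'$ come from two sequences that first differ at index $j$. The common prefix is unitary, so it can be cancelled without changing $\|W(z)-W'(z)\|_{op}$. Apply what remains of $W$ to $v$. The result is a Laurent polynomial in $z$ with leading coefficient
$$Y_jav\cdot\prod_{i>j}\langle Y_iav,v\rangle,$$
and similarly for $W'$. Comparing these two Fourier coefficients, we find
$$\max_{|z|=1}\|W(z)-W'(z)\|_{op}\geq2^{-k}e^{-O(\ell^{8/5})}\geq e^{-O(n^{24/25})}.$$

Now put $z=\pm(1+ix)/(1-ix)$. With both signs, the interval $x\in[-1,1]$ covers the circle; fix one sign. The real and imaginary parts of the entries of $(1+x^2)^{Mk}W(z)$ are polynomials in $x$ of degree at most $L=2Mk$. The coefficients of such a polynomial are bounded by $e^{O(k)}$ times its maximum on $[-1,1]$. So for large $n$ these polynomial maps have norm at most $e^n$ and are $e^{-n}$-separated. There are between $e^{cn/3}$ and $2^n$ of them.

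Proposition~\ref{projection} applies with $Q\leq C_0(1+2M)n$. By the Borel--Cantelli lemma, for almost every $z$ and all large $n$, the ball of radius $4n$ for the pair $(a\omega(z),b)$ contains $e^{c'n}$ elements that are $e^{-C'n}$-separated. Here $c'$ and $C'$ depend only on $G$.

For almost every fixed $b$, this holds for almost every $(a,z)$. Right multiplication by $\omega(z)$ preserves Haar measure, so Fubini's theorem finishes the proof.
\end{proof}

\begin{remark}\label{limittwo}
The almost Diophantine criterion of \cite{BdS} concerns events of exponentially small probability. Proposition~\ref{projection} only counts values, and gives no control over such events. This is why Theorem~\ref{netthm} bounds the diameter rather than the gap.
\end{remark}

\subsection{Values of polynomials at a typical point}

It remains to prove Proposition~\ref{projection}. In this subsection, all implied constants are absolute.

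The idea is the following. If two polynomials of $\cF$ nearly agree at $x$, their difference passes through all intermediate sizes near $x$. The differences attached to distinct points $x$ have clusters of zeros at distinct places, which makes them transverse. An argument in the style of Kaufman's projection theorem \cite{Kau} then forces the set of values to branch at most scales. A set with only $e^n$ elements cannot do this.

We need two lemmas. The first is the transversality statement.

\begin{lemma}\label{transverse}
There is an absolute constant $A$ such that the following holds for $\epsilon>0$ small and integers $1\leq J,L\leq1/\epsilon$. Let $h_0,h_1$ be nonzero real polynomials of degree at most $L$, and let $x_0,x_1\in[-1,1]$. Assume that:
\begin{itemize}
\item each $h_i$ has a zero in the disc $|z-x_i|<\epsilon^{10}$;
\item each $h_i$ has at most $J$ zeros in the annulus $\epsilon^{10}\leq|z-x_i|\leq\epsilon^{-10}$;
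\item $h_0$ has no zero in the disc $|z-x_1|\leq\epsilon$.
\end{itemize}
Then
$$\big|\{y\in[-1,1]\ \big|\ |h_1(y)-h_0(y)|\leq\epsilon^{AJ}|h_0(y)|\}\big|\ll L\epsilon.$$
\end{lemma}

The second is a porosity estimate. The \emph{density} of a set $E$ in an interval $I$ is $|E\cap I|/|I|$.

\begin{lemma}\label{shells}
Fix $B>0$, let $n$ be large, and put $\Delta=\lfloor n^{1/10}\rfloor$. Let $1\geq r_0>r_1>\dots>r_k=e^{-\Delta}r_0$ be a geometric progression with $\Delta\leq k\leq2n\Delta$. Let $E\subset[-1,1]$ have measure at least $n^{-B}$. Then, for all $y$ in a subset of $E$ of measure at least $|E|/2$, the set $E$ has density at least $n^{-B-1}$ in at least half of the intervals $y+[r_{i+1},r_i]$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{projection}]
For each coordinate, choose a maximal $\frac12e^{-n}$-separated set among the corresponding coordinate functions of $\cF$. A member of $\cF$ is determined by its nearest neighbors in these $D$ sets, so one of them has at least $(\#\cF)^{1/D}$ elements. We may thus assume that $D=1$ and that $\cF$ is $\frac12e^{-n}$-separated.

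Partition $\R$ into half-open cells of length $e^{-Q}$. Let $E_0$ be the set of $x\in[-1,1]$ for which the values $f(x)$ occupy fewer than $\frac12\#\cF$ cells. For $x\notin E_0$, keeping every other cell gives the required points. We suppose that $|E_0|>n^{-2}$ and seek a contradiction.

Let $K$ be a large absolute integer, and choose $C_0$ large in terms of $K$. Put
$$\Delta=\lfloor n^{1/10}\rfloor,\qquad\epsilon=e^{-2\Delta},\qquad J=\Big\lfloor\frac Q{1000Kn}\Big\rfloor\geq1,\qquad w=KJ\Delta.$$
Note that $Q\leq n^2$ for large $n$.

\medskip
\noindent\underline{Step 1: Thin levels.}
For $g\in\cF$, $y\in[-1,1]$ and an integer $t$, let
$$m(g,y,t)=\log\#\{f\in\cF\ |\ |f(y)-g(y)|\leq e^{-t}\}.$$
Say that $t$ is \emph{thin} for $(g,y)$ if $m(g,y,t-w)-m(g,y,t+w)\leq\Delta$. The function $m$ is non-increasing in $t$, with values in $[0,n]$. So for each $(g,y)$, at most $2wn/\Delta\leq Q/500$ integers are not thin.

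We will use the following observation.
\begin{quote}
$(\ast)$ Fix $f\in\cF$, $y$ and $t$. Consider the $g\in\cF$ such that $t$ is thin for $(g,y)$ and $|g(y)-f(y)|\leq\frac14e^{-t+w}$. Their values $g(y)$ are covered by at most $e^\Delta$ intervals of length $4e^{-t-w}$.
\end{quote}
To see this, let $I$ be the interval of radius $\frac12e^{-t+w}$ about $f(y)$, and let $M$ be the number of members of $\cF$ whose value at $y$ lies in $I$. For $g$ as in $(\ast)$, we have $e^{m(g,y,t-w)}\geq M$. So the interval of radius $e^{-t-w}$ about $g(y)$, which lies in $I$, accounts for at least $e^{-\Delta}M$ of these members. At most $e^\Delta$ such intervals can be pairwise disjoint, and $(\ast)$ follows.

\medskip
\noindent\underline{Step 2: Choice of a range of scales.}
For $x\in E_0$, at least half of the members of $\cF$ share their cell with another member. Choose, measurably in $x$, a permutation $\sigma_x$ of $\cF$ that preserves the cells and moves all of those members. Give $\cF$ the counting measure. Then the set
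$$\Omega=\{(g,x)\in\cF\times E_0\ |\ \sigma_xg\neq g\}$$
has measure at least $\frac12n^{-2}\#\cF$.

Fix $(g,x)\in\Omega$ and write $h=\sigma_xg-g=c_h\prod_\zeta(z-\zeta)$. For $s\geq0$, let
$$\psi(s)=-\log|c_h|-\sum_\zeta\log\max(e^{-s},|x-\zeta|).$$
By Jensen's formula, $-\psi(s)$ is the mean of $\log|h|$ on the circle $|z-x|=e^{-s}$. The function $\psi$ is concave, and its slope at $s$ is the number of zeros in the disc $|z-x|<e^{-s}$. Its limit at infinity is $-\log|h(x)|\geq Q$.

For $y\in[-1,1]$ we have $|y-\zeta|\leq3\max(1,|x-\zeta|)$, so the bound $\|h\|_\infty\geq\frac12e^{-n}$ gives $\psi(0)\leq3n$. The bound $\|h\|_\infty\leq2e^n$ gives $\psi(0)\geq-O(n)$.

For $i\geq0$, let $s_i=i\Delta$ and $t_i=\lfloor\psi(s_i)\rfloor$, so that $t_{i+1}-t_i\leq2L\Delta$. Call $i$ \emph{regular} if
\begin{equation}\label{regular}
\begin{gathered}
h\text{ has a zero in }|z-x|<e^{-s_i-25\Delta},\\
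h\text{ has at most }J\text{ zeros in }e^{-s_i-25\Delta}\leq|z-x|\leq e^{-s_i+25\Delta}.
\end{gathered}
\end{equation}
A zero belongs to at most $51$ of these annuli, so the second condition fails for at most $51L/J$ indices. Among the indices with $t_{i+1}>t_i$, the first condition fails for at most $25$. The intervals $[t_i,t_{i+1})$ with $i$ not regular thus have total length
$$O\Big(\frac{L^2\Delta}J+L\Delta\Big)=O(Ln^{1/2})=o(Q),$$
where we used $Q\geq Ln^{3/5}$. The intervals in which more than a quarter of the integers are not thin for $(g,x)$ have total length at most $Q/125$. The intervals with $t_{i+1}\leq Q$ have total length at least $Q/2$.

Hence there is a regular $i$ with $t_{i+1}\leq Q$ such that at least three quarters of the integers in $[t_i,t_{i+1})$ are thin for $(g,x)$. By regularity, the slope of $\psi$ is at least $1$ on $[0,s_{i+1}]$. So $t_{i+1}-t_i\geq\Delta$, and the integers $s_i,t_i,t_{i+1}$ are all $O(n^2)$.

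By the pigeonhole principle, there is a set $\Omega'\subset\Omega$ of measure at least $n^{-O(1)}\#\cF$ on which $(s_i,t_i,t_{i+1})$ takes a constant value $(s,t',t'')$. For integers $t'\leq t\leq t''$, put
$$r_t=\exp\Big(-s-\Delta\frac{t-t'}{t''-t'}\Big),$$
and for $t<t''$ let $S_t=[r_{t+1},r_t]$. Then $|S_t|\geq r_t/4n$.

We claim that if $(g,x)\in\Omega'$, if $x-y\in S_t$, and if $y$ is at distance at least $\epsilon r_t$ from all zeros of $h=\sigma_xg-g$, then
\begin{equation}\label{size}
e^{-t-w/4}\leq|h(y)|\leq e^{-t+w/4}.
\end{equation}
Indeed, write $x-y=e^{-\sigma}$, with $\sigma\in[s,s+\Delta]$. By \eqref{regular}, the slope of $\psi$ varies by at most $J$ on $[s,s+\Delta]$, so $\psi(\sigma)=t+O(J\Delta)$. Moreover,
$$\log|h(y)|+\psi(\sigma)=\sum_\zeta\log\frac{|y-\zeta|}{\max(e^{-\sigma},|x-\zeta|)}.$$
Each zero in the annulus of \eqref{regular} contributes $O(\Delta)$, and each other zero contributes $O(e^{-\Delta})$. Thus $\log|h(y)|=-t+O(J\Delta)$, which gives \eqref{size} when $K$ is large.

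\medskip
\noindent\underline{Step 3: Many coincidences.}
For a proportion $n^{-O(1)}$ of the $g\in\cF$, the set $E_g=\{x\,|\,(g,x)\in\Omega'\}$ has measure at least $n^{-O(1)}$. Apply Lemma~\ref{shells} to each such set, with the progression $(r_t)$. For half of the points $y\in E_g$, at least a quarter of the integers $t\in[t',t'')$ are thin for $(g,y)$ and also satisfy $|E_g\cap(y+S_t)|\geq n^{-O(1)}|S_t|$.

We can therefore fix one integer $t$ such that, with $r=r_t$, the set
$$\Xi=\{(g,x,y)\ |\ (g,x)\in\Omega',\ y\in[-1,1],\ x-y\in S_t,\ t\text{ is thin for }(g,y)\}$$
has measure at least $n^{-O(1)}r\,\#\cF$.

Since each $\sigma_x$ is a permutation, there is an $f\in\cF$ such that, writing $g_x=\sigma_x^{-1}f$, the set
$$\Xi_f=\{(x,y)\ |\ (g_x,x,y)\in\Xi\}$$
has measure at least $n^{-O(1)}r$. Put $h_x=f-g_x$, and remove from $\Xi_f$ the pairs for which $y$ is within $\epsilon r$ of a zero of $h_x$. These pairs have measure at most $4L\epsilon r$, so the lower bound persists. Now \eqref{size} holds for $h_x(y)$ throughout $\Xi_f$.

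By $(\ast)$, for each fixed $y$, the values $h_x(y)$ with $(x,y)\in\Xi_f$ lie in at most $e^\Delta$ intervals of length $4e^{-t-w}$. Let $\Theta$ be the set of triples $(x,x',y)$ such that $(x,y)$ and $(x',y)$ belong to $\Xi_f$ and $|h_x(y)-h_{x'}(y)|\leq4e^{-t-w}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{many}
|\Theta|\geq\tfrac12e^{-\Delta}|\Xi_f|^2\geq n^{-O(1)}e^{-\Delta}r^2.
\end{equation}

\medskip
\noindent\underline{Step 4: Few coincidences.}
Let $(x,x',y)\in\Theta$. Then $|x-x'|\leq r$ and $|x-y|\leq r$. By \eqref{size}, if $K$ is large in terms of $A$,
$$|h_{x'}(y)-h_x(y)|\leq4e^{-3w/4}|h_x(y)|\leq\epsilon^{AJ}|h_x(y)|.$$
The triples for which $x'$ is within $\epsilon r$ of a zero of $h_x$ have measure $O(L\epsilon r^2)$.

For any other pair $(x,x')$ that occurs, make the change of variable $z\mapsto(z-x)/r$. Since $e^{-s-\Delta}\leq r\leq e^{-s}$, the conditions \eqref{regular} show that $h_x$ and $h_{x'}$ satisfy the hypotheses of Lemma~\ref{transverse}. So the corresponding $y$ form a set of measure $O(L\epsilon r)$.

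Altogether, $|\Theta|\ll L\epsilon r^2\leq ne^{-2\Delta}r^2$. This contradicts \eqref{many} for large $n$.
\end{proof}

We finish with the proofs of the two lemmas.

\begin{proof}[Proof of Lemma~\ref{transverse}]
Let $R=h_1'/h_1-h_0'/h_0$. We show that for a large absolute constant $A'$, the set
$$S=\{y\in[-1,1]\ |\ |R(y)|\leq\epsilon^{A'J}\}$$
has measure at most $10\epsilon$.

This implies the lemma with $A=A'+1$. Indeed, up to finitely many points, the part of the set in the lemma that lies outside $S$ is a union of $O(L)$ intervals containing no zero of $h_0h_1$. On each of them, $\log|h_1/h_0|$ is bounded by $2\epsilon^{AJ}$ and its derivative $R$ exceeds $\epsilon^{A'J}$ in absolute value. So each has length at most $4\epsilon$.

Let $p(z)=\prod_\zeta(z-\zeta)/\max(1,|\zeta|)$, where $\zeta$ runs over the zeros of $h_0$ and $h_1$ in their respective annuli. There are at most $2J$ factors. The function $F=pR$ is holomorphic near the region
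$$\mathcal R=\{z\in\C\ |\ |z|\leq\tfrac12\epsilon^{-10},\ |z-x_0|\geq2\epsilon^{10},\ |z-x_1|\geq2\epsilon^{10}\}.$$
Expanding $R$ in partial fractions gives $|F|\leq2L\epsilon^{-10}\epsilon^{-20J}\leq\epsilon^{-32J}$ on $\mathcal R$. The hypotheses also imply $|x_0-x_1|\geq\epsilon-\epsilon^{10}$.

Choose a circle centered at $x_1$, of radius between $\epsilon/8$ and $\epsilon/4$, at distance at least $\epsilon/50J$ from the zeros of $p$. It surrounds a zero of $h_1$ and no zero of $h_0$. By the argument principle, $|R(z^*)|\geq1$ at some point $z^*$ of this circle. Each factor of $p(z^*)$ has modulus at least $\epsilon^3$, so $|F(z^*)|\geq\epsilon^{6J}$.

Suppose that $|S|>10\epsilon$, and let $M=20J$. We can pick points $y_1,\dots,y_{3M}$ in $S$ that are at distance at least $\epsilon$ from $x_0$ and $x_1$, and at distance at least $\epsilon/M$ from one another. Put
$$\phi(z)=\frac{(z-x_0)^M(z-x_1)^M}{\prod_j(z-y_j)}.$$
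For small $\epsilon$, we have $|\phi(z^*)|\geq\epsilon^{3M}$, while $|\phi|\leq\epsilon^{6M}$ on the three circles that bound $\mathcal R$. The residue theorem gives
$$F(z^*)\phi(z^*)=\frac1{2\pi i}\int_{\partial\mathcal R}\frac{F(z)\phi(z)}{z-z^*}\,dz-\sum_j\frac{F(y_j)\operatorname{Res}_{y_j}\phi}{y_j-z^*}.$$
The left-hand side has modulus at least $\epsilon^{66J}$, and the integral is $O(\epsilon^{88J})$. In the sum,
$$|F(y_j)|\leq4^J\epsilon^{A'J},\qquad|\operatorname{Res}_{y_j}\phi|\leq4^M(M/\epsilon)^{3M},\qquad|y_j-z^*|\geq\epsilon/2.$$
As $M\leq20/\epsilon$, the sum is at most $\epsilon^{A'J-O(J)}$. This is a contradiction when $A'$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{shells}]
Let $\theta=n^{-B-1}$. We use two grids: the dyadic intervals of length at most $1$, and their translates by $\frac13$. Any interval of length less than $\frac132^{-j}$, with $j\geq0$, lies in an interval of length $2^{-j}$ of one of the two grids.

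Call a grid interval a \emph{hole} if $E$ has density at most $2\theta$ in it. The maximal holes of one grid are disjoint, so the holes together contain a part of $E$ of measure at most $16\theta\leq|E|/4$.

Let $q$ be the least integer with $2^q\geq2^{10}n$. Call a grid interval \emph{porous} if a proportion at least $c$ of its descendants $q$ generations below are holes. Here $c>0$ is a small absolute constant.

Let $y\in E$ be a point at which more than half of the intervals $y+[r_{i+1},r_i]$ are \emph{sparse}, meaning that $E$ has density less than $\theta$ in them. The intervals $[r_{i+1},r_i]$ all have the same logarithmic length, which lies between $1/2n$ and $1$. The sparse ones have total logarithmic length at least $\Delta/2$. So there are $\gg\Delta$ integers $j\geq4$ for which the sparse intervals meeting $y+[2^{-j-1},2^{-j}]$ have total length $\gg2^{-j}$.

For such a $j$, these sparse intervals have length at least $2^{-j}/8n$ and lie in $[y,y+e2^{-j}]$. The latter is contained in a grid interval $I$ of length $2^{4-j}$. The descendants of $I$ that are $q$ generations below it have length at most $2^{-j}/64n$. Those contained in a given sparse interval therefore cover at least three quarters of it, and those among them that are not holes cover at most half of it, by Markov's inequality. Hence $I$ is porous.

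It follows that $y$ lies in $D\gg\Delta/q$ porous intervals of a single grid, whose generations are distinct and congruent modulo $q$. Fix the grid and the residue class. Inside a porous interval, the points that lie in no hole are confined to a proportion $1-c$ of its descendants $q$ generations below. By induction, the points of $[-1,1]$ that lie in $D$ such porous intervals and in no hole have measure at most $4(1-c)^D$. Summing over the two grids and the $q$ residue classes gives at most $8q(1-c)^D$. Since $D\gg n^{1/10}/\log n$, this is less than $|E|/4$ for large $n$.
\end{proof}

\end{document}
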